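# Convex Least Squares up to the Boundary: Exact Rates of Uniform Convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** The least squares estimator of a multivariate convex regression function is known to converge uniformly on compact subsets of the interior of its domain. We determine how far towards the boundary this convergence extends, and how fast it is. Suppose that the design density is bounded away from zero and infinity on a convex body, the errors are sub-Gaussian and the regression function is bounded. In every dimension $d\ne4$, the uniform error over the points of halfspace depth at least $\delta$ is at most of order
$$\left(\frac{\log(2/\delta)}{n\delta}\right)^{1/(d+2)}+(n\delta)^{-2/(3d)},$$
provided this quantity is small. On a ball this is the exact worst-case order for $d=2,3$ and $d\ge5$. For $d=4$ a logarithmic gap remains. In all dimensions the estimator is strongly uniformly consistent down to any depth $\delta_n\gg(\log n)/n$, and it is consistent along a sequence of points if and only if $n$ times their depth diverges.

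## 1 Introduction

Let $\mathfrak X\subset\mathbb R^d$ be compact and convex, and let $(X_1,Y_1),\dots,(X_n,Y_n)$ be independent observations from the model
$$Y=\phi(X)+\epsilon,\qquad \mathbf E(\epsilon\mid X)=0,\tag{1}$$
where $X\in\mathfrak X$ and $\phi$ is convex. We study the function $\hat\phi_n$ that minimizes the residual sum of squares among all convex functions. No bound is imposed on its values or slopes.

For $d=1$ this estimator goes back to Hildreth (1954). Hanson and Pledger (1976) proved its consistency, Groeneboom et al. (2001) found its limit law, and Dümbgen et al. (2004) obtained uniform rates. For general $d$, Seijo and Sen (2011, Theorem 3.1) proved that $\hat\phi_n\to\phi$ almost surely, uniformly on compact subsets of the interior $\mathfrak X^\circ$, and deduced the convergence of the subdifferentials. Lim and Glynn (2012) proved a related result. These multivariate theorems give no rate, and the compact set must stay fixed. Some restriction on the set is needed, because the estimator can be inconsistent at boundary points (Ghosal and Sen, 2017; Liao et al., 2024).

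Later multivariate work has concentrated on squared error. Han and Wellner (2016) bounded the risk of estimators with bounded values. Kur et al. (2024) showed that least squares is suboptimal for $d\ge5$, and treated the unrestricted estimator on a grid. For estimators with bounded values or slopes, Wang (2026) found the exact worst-case risk, and Cheng and Zhang (2026) studied the risk at a fixed strongly convex function. Peng (2026) obtained sup-norm rates for multivariate Lipschitz least squares, without convexity. We know of no published sup-norm rate for $\hat\phi_n$ when $d\ge2$.

We replace the compact set in the theorem of Seijo and Sen by the set of all points of depth at least $\delta$, where $\delta$ may decrease with $n$, and prove an exponential bound for the uniform error there. The bound holds in every dimension and on every convex body, and requires no smoothness or curvature of $\phi$. On a fixed compact set the worst-case rate is $n^{-1/(d+2)}$ for $d\le3$ and $n^{-2/(3d)}$ for $d\ge5$. Our distributional assumptions are stronger than those of Seijo and Sen, and we treat only the stochastic design.

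The strategy of contradicting optimality by a local perturbation comes from Groeneboom et al. (2001) and Dümbgen et al. (2004). In several dimensions a convex function is easy to raise locally and hard to lower locally. We lower it by truncating its conjugate, at a point chosen so that the change cannot spread far. To work near the boundary we use Macbeath regions, as in the theory of random polytopes (Bárány and Larman, 1988).

Section 2 describes the estimator and the perturbations. Section 3 states the main results and derives them from a series of lemmas, which are proved in Section 4. The Appendix contains two results from convex geometry.

## 2 Characterization and finite sample properties

We write $|S|$ for the volume of $S$, and $\|\psi\|_S=\sup_S|\psi|$. A *convex body* is a bounded convex set with nonempty interior. We abbreviate $\sum_{i:X_i\in S}a(X_i)\epsilon_i$ to $\sum_Sa\epsilon$, treat similar sums in the same way, and omit $S$ when all points are included. The number of design points in $S$ is $N_n(S)$. We set $\phi=+\infty$ off $\mathfrak X$.

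### 2.1 The estimator

The fitted values are unique. Following Seijo and Sen (2011), $\hat\phi_n$ is the largest convex function taking these values. It is polyhedral, and finite exactly on $H_n=\mathrm{Conv}(X_1,\dots,X_n)$. Throughout,
$$f=\hat\phi_n,\qquad e=f-\phi .$$
Their Lemma 2.4(i), the projection inequality, says that
$$\sum a\epsilon\le\sum ae\qquad\text{whenever $f+a$ is finite and convex on $H_n$.}\tag{2}$$

### 2.2 Raising and lowering the fit

A *cap* is a function $u=(\ell-f)_+\not\equiv0$ with $\ell$ affine. Its *base* is the convex set $S=\{u>0\}$, and its *height* is $h=\max u$. Since $f+u=\max(f,\ell)$, inequality (2) applies to $a=u$. The next lemma gives a perturbation in the other direction.

**Lemma 2.1.** *Suppose that $f\ge0=f(0)$, and that $f\le t$ on the unit ball of some Euclidean norm. Let $s=t/4>0$. There are convex, $2t$-Lipschitz functions $F_1,F_2$ on $\mathbb R^d$, with $F_1(0)=0$, such that $v=F_1-F_2$ has the following properties.*

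*(i) $0\le v\le s=v(0)$, and $f-v$ is convex.*

*(ii) If $v(y)>0$, then $f(y)=F_1(y)$ and $f(\lambda y)\ge\lambda f(y)-s$ for all $\lambda\in[0,1]$.*

**Proof.** The conjugate $f^*$ is finite, continuous and nonnegative, and $f^*(0)=0$. The set $P=\{f^*\le s\}$ is compact, and its elements have norm at most $s+t$. Define
$$F_1(y)=\max_{p\in P}\{\langle p,y\rangle-f^*(p)\},\qquad F_2(y)=\max_{p\in P}\langle p,y\rangle-s,\qquad F_3(y)=\sup_{p\notin P}\{\langle p,y\rangle-f^*(p)\}.$$
Then $0\le v\le s=v(0)$ and $f=\max(F_1,F_3)$.

Suppose $v(y)>0$, and let $p$ attain $F_1(y)$. Then $f^*(p)<s$. The segment from $p$ to any $q\notin P$ contains a point $q'$ with $f^*(q')=s$. By concavity, $\langle q,y\rangle-f^*(q)\le\langle q',y\rangle-s\le F_2(y)$. Thus $F_3(y)\le F_2(y)$, so $f(y)=F_1(y)$. Moreover $f(\lambda y)\ge\lambda\langle p,y\rangle-f^*(p)\ge\lambda f(y)-s$. It follows that $f-v=\max(F_2,F_3)$ where $v>0$, and this identity is obvious where $v=0$. ∎

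### 2.3 Depth and sections

For $x\in\mathfrak X$ put
$$M(x)=(\mathfrak X-x)\cap(x-\mathfrak X),\qquad D(x)=|M(x)|,\qquad \mathfrak X_\delta=\{x\in\mathfrak X:D(x)\ge\delta\}.$$
The set $x+M(x)$ is the Macbeath region at $x$. Every halfspace containing $x$ cuts off volume at least $D(x)/2$ from $\mathfrak X$. For interior $x$, some such halfspace cuts off at most $(2d)^dD(x)$ (Lemma A.1 with $\phi=0$). Thus $D$ is equivalent to halfspace depth, and $\mathfrak X_\delta$ to a floating body. We often use the inclusion
$$M((1-\lambda)x+\lambda x')\supset(1-\lambda)M(x),\qquad x,x'\in\mathfrak X,\ 0\le\lambda\le1 .$$

For a convex function $\psi$, a point $x$ interior to its domain, and $t>0$, define the symmetric convex body
$$Q_\psi(x,t)=\{y:\psi(x+y)+\psi(x-y)-2\psi(x)\le t\}.$$
By convexity, for $0\le\lambda\le1$, $p\in\partial\psi(x)$ and $y\in Q_\psi(x,t)$,
$$Q_\psi(x,\lambda t)\supset\lambda Q_\psi(x,t),\qquad 0\le\psi(x+y)-\psi(x)-\langle p,y\rangle\le t.\tag{3}$$

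## 3 Consistency of the least squares estimator

### 3.1 Stochastic design

The observations are i.i.d., and we assume the following.

- **(A1)** $\mathfrak X$ is a compact convex set of volume one. The law $\nu$ of $X$ has a density between $1/\kappa$ and $\kappa$ on $\mathfrak X$.
- **(A2)** $\mathbf E(\exp(\lambda\epsilon)\mid X)\le\exp(\sigma^2\lambda^2/2)$ for all real $\lambda$.
- **(A3)** $\phi$ is continuous and convex on $\mathfrak X$, and $\|\phi\|_{\mathfrak X}\le B$.

The errors may be heteroscedastic. Constants $c,C>0$ depend only on $d,\kappa,\sigma,B$ and on any subscripts they carry. In particular they do not depend on the shape of $\mathfrak X$. Where measurability is in doubt, exceptional events are given outer probability. By (3) and (A3),
$$ctM(x)\subset Q_\phi(x,t)\subset M(x),\qquad 0<t\le1.\tag{4}$$

### 3.2 Main results

Define
$$g_k(t)=0\quad(k\le3),\qquad g_4(t)=t^{-2}\log^2(1+1/t),\qquad g_k(t)=t^{-k/2}\quad(k\ge5).$$

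**Theorem 3.1.** *Assume (A1)–(A3). If $\delta,t\in(0,1]$ and $n\delta t^d\ge C\{t^{-2}\log(2/\delta)+g_d(t)\}$, then*
$$\mathbf P\left(\|\hat\phi_n-\phi\|_{\mathfrak X_\delta}>t\right)\le\exp(-cn\delta t^{d+2}).$$

For $d\ne4$ the condition holds whenever $Cr_n(\delta)\le t\le1$, where
$$r_n(\delta)=\left(\frac{\log(2/\delta)}{n\delta}\right)^{1/(d+2)}+(n\delta)^{-2/(3d)}.$$
For $d=4$ the second term is to be replaced by $\{\log^2(2+n\delta)/(n\delta)\}^{1/6}$.

The second theorem concerns a single point, which may be arbitrarily close to the boundary. It also bounds the subgradients.

**Theorem 3.2.** *Assume (A1)–(A3). Let $x\in\mathfrak X^\circ$, $t\in(0,1]$ and $Q=Q_\phi(x,t)$. If $n|Q|\ge C\{t^{-2}+g_{d+1}(t)\}$, then with probability at least $1-\exp(-cnt^2|Q|)$ we have $\|\hat\phi_n-\phi\|_{x+Q/2}\le t$ and*
$$|\langle\xi-p,y\rangle|\le5t\qquad\text{for all }\xi\in\partial\hat\phi_n(x),\ p\in\partial\phi(x),\ y\in Q .$$

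**Corollary 3.1.** *Assume (A1)–(A3).*

*(i) If $n\delta_n/\log n\to\infty$, then $\|\hat\phi_n-\phi\|_{\mathfrak X_{\delta_n}}\to0$ almost surely.*

*(ii) For a deterministic sequence $x_n\in\mathfrak X^\circ$, we have $\hat\phi_n(x_n)-\phi(x_n)\to0$ in probability if and only if $nD(x_n)\to\infty$.*

The third theorem gives matching lower bounds.

**Theorem 3.3.** *Assume (A1), and let the errors be $N(0,\sigma^2)$ and independent of the design.*

*(i) Let $\phi$ satisfy (A3), and let $x\in\mathfrak X^\circ$ and $t>0$. There is a convex $\psi$ with $\phi\le\psi\le\phi+(d+1)t$ such that, under one of $\phi$ and $\psi$, any given estimator has error at least $t/2$ at $x$ with probability at least $\frac14\exp(-Cnt^2|Q_\phi(x,t)|)$.*

*(ii) Let $\mathfrak X$ be a ball, $d\ge2$ and $\delta\le c$. For every estimator there is a $\phi$ satisfying (A3) under which, with probability at least $c$, its uniform error on $\mathfrak X_\delta$ is at least*
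$$c\min\left\{1,\left(\frac{\log(2/\delta)}{n\delta}\right)^{1/(d+2)}\right\}.$$

*(iii) Let $d\ge5$. If $x\in\mathfrak X^\circ$ and $\phi(y)=\|y-x\|_1$, then $\|\hat\phi_n-\phi\|_U\ge cn^{-2/(3d)}$ with probability tending to one, for every neighborhood $U\subset\mathfrak X$ of $x$. If $\mathfrak X$ is a ball and $C/n\le\delta\le c$, then for some $\phi$ satisfying (A3) we have $\|\hat\phi_n-\phi\|_{\mathfrak X_\delta}\ge c(n\delta)^{-2/(3d)}$ with probability at least $1/2$.*

On a ball, therefore, $r_n(\delta)$ is the exact worst-case order of the error of $\hat\phi_n$ for $d=2,3$ and $d\ge5$, whenever $\delta$ and $r_n(\delta)$ are small. For $d=2,3$ it is also the minimax rate. For every $d\ge2$, part (ii) shows that no estimator is uniformly consistent over (A3) on a region of lower depth order than that of Corollary 3.1(i). That region omits only a shell whose width may be any sequence $\gg(\log n/n)^{2/(d+1)}$.

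Now let $\mathfrak X$ be any convex body, and fix a compact subset of $\mathfrak X^\circ$ with nonempty interior. Part (i), applied at the vertex of a cone, gives the lower bound $n^{-1/(d+2)}$. Hence the worst-case rate is $n^{-1/(d+2)}$ for $d\le3$ and $n^{-2/(3d)}$ for $d\ge5$. For $d=4$ it lies between $n^{-1/6}$ and $(\log^2n/n)^{1/6}$, and we have not closed this gap.

Part (i) also shows that the exponent in Theorem 3.2 is optimal up to a constant at each individual $\phi$ and $x$. This is a benchmark of the kind introduced by Cai and Low (2015).

### 3.3 Proof of the main results

**Step I.** We first construct an event on which the rest of the argument is deterministic. Fix a convex body $W_0$ and a number $z\ge1$; no constant will depend on either. For a convex body $W$ define
$$w(W)=1+\log\frac{|\mathrm{Conv}(W\cup W_0)|^2}{|W|\,|W_0|},\qquad V(W)=\frac{n|W|}{w(W)}.$$
Thus $V(W)$ is the sample size in $W$, discounted for the distance of $W$ from $W_0$. By Lemma A.2,
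$$\max\left\{\frac{w(W)}{w(W')},\frac{w(W')}{w(W)}\right\}\le C\log\frac{2|W'|}{|W|}\qquad\text{if }W\subset W'.\tag{5}$$
In particular $V(W')\ge cV(W)$, and the two are comparable when the volumes are.

Let $Q,Q'$ be symmetric convex bodies, let $K\ge1$, and suppose that
$$Q\subset KQ',\qquad x-x'\in KQ'.\tag{6}$$
Comparing both $x+Q$ and $x'+Q'$ with $x'+2KQ'$ gives $w(x'+Q')\le CK\log(2+|Q'|/|Q|)\,w(x+Q)$. Hence
$$V(x'+Q')\ge c_K\max(1,|Q'|/|Q|)^{1/2}\,V(x+Q).\tag{7}$$

Put $\bar t=\min(t,1)$ and $G_k(t)=z(1+t^{-2})+g_k(t)$ for $k\in\{d,d+1\}$. These functions are decreasing, are at least $z$, and are at most $3z$ when $t\ge1$. They satisfy
$$G_k(t/K)\le K^{d+4}G_k(t)\quad(K\ge1),\qquad cG_d(t)\le G_{d+1}(t)\le C\bar t^{-1/2}G_d(t).$$
For a convex set $P$ write $P^+=P+\frac12(P-P)$.

**Lemma 3.1.** *With probability at least $1-\exp(-z)$, the following hold for all convex bodies $W$ and all $\tau>0$.*

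*(a) $\sum_W(1+\epsilon^2)\le C\{n|W|+zw(W)\}$.*

*(b) For every convex $S\subset W$,*
$$\Big|\sum_S\epsilon\Big|+|N_n(S)-n\nu(S)|\le C\tau\{n|W|+w(W)G_{d+1}(\tau)\}.$$

*(c) If $W$ is defined by at most $2d+2$ weak or strict linear inequalities, and $\psi:W^+\to[-1,1]$ is convex, then*
$$\Big|\sum_W\psi\epsilon\Big|\le C\tau\{n|W|+w(W)G_d(\tau)\}.$$

In Steps II–V we work on this event. By (a), and by (b) with $\tau$ a small constant, every $W$ with $V(W)\ge Cz$ satisfies
$$\sum_W(1+|\epsilon|)\le Cn|W|,\qquad\text{and}\qquad N_n(W^\circ)\ge cn|W|\ \text{ if }W\subset\mathfrak X.\tag{8}$$

**Step II.** We next bound the error in terms of the geometry of $f$ itself. Let $\theta=1/(2d)$. For a symmetric convex body $Q\subset M(x)$ define two *scores*,
$$\Theta_1(x,Q,t)=\frac{V(x+Q)}{G_{d+1}(t)},\qquad \Theta_2(x,Q,t)=\frac{V(x+Q)}{G_d(t)}\left(\frac{\bar t^{\,d}D(x)}{|Q|}\right)^{1-\theta}.$$
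Both are at most $n$. Suppose that (6) holds, $t\le Kt'$ and $D(x)\le KD(x')$. The bounds on $w$ and $G_k$ show that either score satisfies
$$\Theta(x',Q',t')\ge cK^{-\gamma}\max(1,|Q'|/|Q|)^{\theta/2}\,\Theta(x,Q,t),\tag{9}$$
where $\gamma$ depends only on $d$.

For $x\in H_n^\circ$ write $\Theta(x,t)=\Theta(x,Q_f(x,t),t)$. Call a score *reliable* if, for each $\eta>0$, there is a constant $C_\eta$ such that $\Theta(x,t)\ge C_\eta$ implies both of the following.

- **(R1)** $V(x+Q_f(x,t))\ge G_d(t)/\eta$.
- **(R2)** Every cap $u$ with $u(x)\ge t$, base $S$ and height $h$ satisfies $|\sum u\epsilon|\le\eta\,t\,h\,n|S|$.

**Lemma 3.2.** *The score $\Theta_1$ is reliable.*

**Lemma 3.3.** *If $\Theta$ is reliable, then $\Theta(x,|e(x)|)\le C$ for every $x\in H_n^\circ$ with $e(x)\ne0$.*

**Step III.** These two lemmas allow us to bound $f$ at all sufficiently deep points.

**Lemma 3.4.** *If $V(x+M(x))\ge Cz$, then $x+\frac34M(x)\subset H_n^\circ$, and $|f|\le C$ on this set.*

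**Step IV.** Boundedness gives Lipschitz bounds, and these improve the estimate of the noise on caps. This step produces the exponent $2/(3d)$.

**Lemma 3.5.** *The score $\Theta_2$ is reliable.*

**Step V.** We can now replace the geometry of $f$ by that of $\phi$.

**Lemma 3.6.** *Let $x\in\mathfrak X^\circ$, $t\le1$ and $Q=Q_\phi(x,t)$. If either score satisfies $\Theta(x,Q,t)\ge C$, then $\|e\|_{x+Q/2}\le t$.*

**Step VI.** Take $W_0=x+Q$, so that $V(x+Q)=n|Q|$. Apply Lemma 3.6 with $\Theta_1$ and $z=cnt^2|Q|$. This gives the first assertion of Theorem 3.2. On the same event, (3) gives, for $y\in Q$,
$$\langle\xi,y/2\rangle\le\phi(x+y/2)-\phi(x)+2t\le\langle p,y/2\rangle+5t/2 .$$
As $Q$ is symmetric, Theorem 3.2 is proved.

Put $\tilde m=|Q|^\theta(t^dD(x))^{1-\theta}$. The same argument with $\Theta_2$ and $z=cnt^2\tilde m$ gives
$$\mathbf P(\|e\|_{x+Q/2}>t)\le\exp(-cnt^2\tilde m)\qquad\text{if }n\tilde m\ge C\{t^{-2}+g_d(t)\}.\tag{10}$$
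We sum this bound over a net, using the fact that $\phi$ can be sharply curved at only a few places.

**Lemma 3.7.** *For $\delta,t\in(0,1]$ there is a finite set $\mathcal N\subset\mathfrak X_\delta$ such that the sets $x+\frac12Q_\phi(x,t)$, $x\in\mathcal N$, cover $\mathfrak X_\delta$. For each $\Lambda\ge1$, at most $(C\Lambda/\delta)^C$ points of $\mathcal N$ satisfy $|Q_\phi(x,t)|\le\Lambda t^d\delta$.*

By (4), $|Q_\phi(x,t)|\ge ct^d\delta$ on $\mathfrak X_\delta$. Group the points of $\mathcal N$ by the dyadic size of $|Q_\phi(x,t)|/(t^d\delta)$. Under the hypothesis of Theorem 3.1, (10) applies to all of them, and
$$\mathbf P(\|e\|_{\mathfrak X_\delta}>t)\le\sum_{j\ge0}(C2^j/\delta)^C\exp(-c2^{j\theta}n\delta t^{d+2}).$$
Since $n\delta t^{d+2}\ge C\log(2/\delta)$, Theorem 3.1 follows. ∎

*Proof of Corollary 3.1.* Part (i) follows from Theorem 3.1 and the Borel–Cantelli lemma. Sufficiency in (ii) follows from Theorem 3.2 and (4). For necessity, suppose that $nD(x_n)$ is bounded along a subsequence. Some halfspace containing $x_n$ then has probability $O(1/n)$. With probability bounded away from zero it contains no design point, and in that case $\hat\phi_n(x_n)=\infty$. ∎

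### 3.4 Proof of the lower bounds

*Part (i).* Take $\psi=\max(\phi,\ell)$, with $\ell$ from Lemma A.1. Then $\psi(x)=\phi(x)+t$, and the Kullback–Leibler divergence between the two sample laws is at most $Cnt^2|Q_\phi(x,t)|$. A test between two laws at divergence $K$ has maximal error probability at least $\frac14\exp(-K)$ (Tsybakov, 2009, Theorem 2.2).

*Part (ii).* Rescale $\mathfrak X$ to the unit ball, and let $\rho$ be small. Choose $J\ge c\rho^{1-d}$ unit vectors $\zeta_j$ at mutual distances at least $7\rho$. In orthonormal coordinates $(y',y^d)$ with last axis $\zeta_j$, put
$$a_j=\frac{1-y^d}{\rho^2},\qquad q_j=\frac14\left(|a_j-1|+\frac{\|y'\|_1}{\rho\sqrt d}\right),\qquad\varphi_j=2-a_j+q_j.$$
On the ball, $\|y'\|\le\rho\sqrt{2a_j}\le\rho(a_j+1)$, so $\varphi_j\le(5-a_j)/2$. The sets $\{a_j<5\}\cap\mathfrak X$ are disjoint. Thus $\phi_0=\max(0,\varphi_1,\dots,\varphi_J)$ is convex, takes values in $[0,3]$, and equals $\varphi_j$ wherever $\varphi_j>0$.

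For $b=1/(32\sqrt d)$, the set $\{q_j\le2b\}$ lies in the ball, and $\varphi_j>0$ on it. We can therefore choose $\rho^{d+1}\asymp\delta$ so that $\{q_j\le b\}\subset\mathfrak X_\delta$.

For $t\le1/2$ let $\phi_j=\max(\phi_0,2-a_j+t)$. The functions $\phi_0,\dots,\phi_J$ are pairwise at distance at least $t$ in $\|\cdot\|_{\mathfrak X_\delta}$, as one sees at the zeros of the $q_j$. Also $0\le\phi_j-\phi_0\le(t-q_j)_+$. Multiply them all by $B/3$, so that (A3) holds. The divergences from $\phi_0$ are then at most $Cn\delta t^{d+2}$. If they are at most $\frac1{10}\log J$, the $J+1$ hypotheses cannot be distinguished with error probability below a positive constant (Tsybakov, 2009, Theorem 2.5). Since $\log J\ge c\log(2/\delta)$, the claim follows.

*Part (iii).* Suppose that $\phi$ equals an affine function plus $\|A(y-x)\|_1$ on a set $U=\{\|A(y-x)\|_1\le b\}\subset\mathfrak X$, where $A$ is invertible and $b>0$ is fixed. Put $n'=n/|\det A|$ and $r=(n')^{-2/(3d)}$. We show that, for a small constant $\eta$, $\mathbf P(\|e\|_U>\eta r)\to1$ uniformly as $n'\to\infty$. This gives both assertions, the second by taking $\phi=B\phi_0/3$.

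We use data-dependent bumps. Related constructions appear in Kur et al. (2024) and Cheng and Zhang (2026).

Subtract the affine function, use $A(y-x)/r$ as coordinates, and measure $f,\phi,e$ in units of $r$. Then $\phi(y)=\|y\|_1$ locally, and the design has intensity of order $N=n'r^d=r^{-d/2}$. Inequality (2) becomes $\sum a\epsilon\le r\sum ae$. Suppose that $|e|\le\eta\le1/4$ on $2\Omega$, where $\Omega=\{\|y\|_1\le5\}$. On $\Omega$ let
$$\psi_0(y)=\max\{3+\|y\|^2/100,\ 2+\|y\|_1/2\}.$$
The first term is the larger for $\|y\|_1\le2$, and the second for $\|y\|_1\ge3$.

Place $\asymp N$ disjoint cubes of side $\sqrt r$ in $\{\|y\|_1\le1\}$. Let $b_j$ be a fixed smooth bump, rescaled to the $j$th cube and to height $cr$, and let $\omega_j$ be the sign of $\sum b_j\epsilon$. For small $c$, the function $\psi=\psi_0+\sum_j\omega_jb_j$ is convex on $\Omega$. Since $\psi<f$ on $\partial\Omega$, we may use $a=(\psi-f)_+\mathbf 1_\Omega$ in (2). With probability tending to one, $N_n(\Omega)\le CN$, and so
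$$\sum a\epsilon\le C\eta rN.\tag{11}$$

On $\Omega$ we have
$$a=\sum_j\omega_jb_j+(\psi_0-\phi)_++R,\qquad R=(\psi_0-f)_+-(\psi_0-\phi)_+ .$$
The first term contributes $\sum_j|\sum b_j\epsilon|$ to (11). The middle half of each cube contains a design point with probability at least $c$, so this sum has mean at least $crN$. Its variance is at most $Cr^2N$ by the Efron–Stein inequality. The second term is deterministic. It contributes $O_P(\sqrt N)$, which is $o_P(rN)$ because $d\ge5$.

To treat $R$, cut $\Omega$ along the hyperplanes $y^j\in\{0,\pm\eta,\pm2\eta,\pm4\eta,\dots\}$ and along $\|y\|_1=4\pm2\eta$. This gives at most $C\log^d(1/\eta)$ cells $P$, each the intersection of a box and a slab. Let $\ell$ be the linear function equal to $\phi$ on $P$. On $P^+\subset2\Omega$ we have $|f-\ell|\le(d+1)\eta$.

On the inner cells $R=-(f-\ell)$, and on the outer cells $R=0$. On the cells where $|\|y\|_1-4|\le2\eta$, put $\lambda=2-\ell/2$. There
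$$R=-(f-\ell)+(f-\ell-\lambda)_+-(-\lambda)_+ .$$
So $R$ is always a signed sum of at most three convex functions bounded by $C\eta$ on $P^+$.

Apply Lemma 3.1(c) to each cell, with $W_0=P$, $z=N^{1-4/d}$ and $\tau=r$. As $G_d(r)\le3N$, with probability tending to one we get $|\sum_\Omega R\epsilon|\le C\eta\log^d(1/\eta)\,rN$. For small $\eta$ the three contributions add up to at least $crN$, contradicting (11). ∎

## 4 Proofs of the lemmas

### 4.1 Proof of Lemma 3.1

We use three standard entropy bounds, the first two due to Bronshtein (1976); see van der Vaart and Wellner (1996, Corollaries 2.7.9 and 2.7.10, and Theorem 2.6.4). Let $T$ be a simplex and $q=\max(d-1,1)/2$.

1. The convex subsets of $T$ are covered by $\exp(C\varepsilon^{-q})$ brackets $S^-\subset S\subset S^+\subset T$ with $|S^+\setminus S^-|\le\varepsilon|T|$.
2. On the standard simplex, the convex functions with sup-norm and Lipschitz constant at most $C$ have a uniform $\varepsilon$-net of size $\exp(C\varepsilon^{-d/2})$.
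3. A Vapnik–Chervonenkis class of sets has $L_2$ covering numbers polynomial in $1/\varepsilon$, uniformly over probability measures.

By Lemma A.2, each $W$ lies in a simplex $T\in\mathcal T_k$ with $k=\lceil w(W)\rceil$ and $|T|\le C|W|$. Fix $k$ and $T$, and put $N=n|T|$ and $L=zk$. We prove the bounds for all such $W$ outside an event of probability $\exp(-C_0L)$, where $C_0$ is any prescribed constant. Since $\#\mathcal T_k\le\exp(Ck)$, a union bound then gives the lemma. It suffices to consider $\tau\le1$. Let $J$ be the least integer with $2^{-J}\le\tau$.

Bernstein's inequality gives $\sum_T(1+\epsilon^2)\le C(N+L)$, which proves (a).

For (b), let $S_j^\pm$ be a bracket for $S$ at level $\varepsilon=2^{-j}$, and put $L_j=2^{jq}+L$. Apply Bernstein's inequality, with a union bound over all levels and all pairs of brackets. Passing from $S_{j-1}^+$ to $S_j^+$, with $S_{-1}^+=\emptyset$, changes the noise sum and the centered count by at most $C(\sqrt{2^{-j}NL_j}+L_j)$. Also
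$$\sum_{S_j^+\setminus S_j^-}(1+|\epsilon|)\le C(2^{-j}N+L_j).$$
Stop at level $J$, and put $\Sigma=\sum_{j\le J}2^{j(q-1)/2}$. The left side of (b) is at most
$$C\{\sqrt N(\sqrt L+\Sigma)+\tau N+\tau^{-q}+(J+1)L\}\le C\tau\{N+\tau^{-2}(L+\Sigma^2)+\tau^{-q-1}\}.$$
This is at most $C\tau\{N+kG_{d+1}(\tau)\}$.

For (c), use coordinates in which $T$ is standard. Then $W$ contains a ball of radius $c$, so $W^+$ contains a $c$-neighborhood of $W$. Hence $\psi|_W$ extends to a convex function on $T$ with sup-norm and Lipschitz constant at most $C$.

Condition on the design. By facts 2 and 3, the functions $\psi\mathbf 1_W$ have $2^{-j}$-nets of size $\exp(C2^{jd/2})$ in $L_2$ of the uniform measure on the design points in $T$. Use sub-Gaussian chaining down to level $J$. Bound the remainder by the Cauchy–Schwarz inequality and (a). This gives
$$\Big|\sum_W\psi\epsilon\Big|\le C\sqrt{N+L}\sum_{j\le J}2^{-j}\sqrt{2^{jd/2}+L}+C\tau(N+L)\le C\tau\{N+kG_d(\tau)\}.\qquad∎$$

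### 4.2 Proof of Lemma 3.2

Property (R1) follows from $G_{d+1}\ge cG_d$.

Let $u=(\ell-f)_+$ satisfy $u(x)\ge t$, and put $Q=Q_f(x,t)$. Take $\xi\in\partial f(x)$. By (3), $u(x+y)\ge t/2$ whenever $y\in Q/2$ and $\langle\nabla\ell-\xi,y\rangle\ge0$. So the base $S$ contains half of $x+Q/2$, and (5) gives
$$|S|\ge c|Q|,\qquad w(S)\le C\log(2+|S|/|Q|)\,w(x+Q),\qquad V(S)\ge cV(x+Q).\tag{12}$$
The level sets of $u$ are convex subsets of $S$. Integrating Lemma 3.1(b) over them gives
$$\Big|\sum u\epsilon\Big|\le Ch\tau\,n|S|\,\{1+G_{d+1}(\tau)/V(S)\}.\tag{13}$$
Take $\tau=c\eta t$. Then (R2) holds for this cap as soon as $V(S)\ge C_\eta G_{d+1}(t)$. By (12), this is the case when $\Theta_1(x,t)$ is large. ∎

### 4.3 Proof of Lemma 3.3

*Negative errors.* We show that
$$\Theta(x,t)\ge C\quad\text{implies}\quad e(x)>-t.\tag{14}$$
Suppose that $e(x)\le-t$. Let $\ell$ support $\phi$ at $x$, and let $u=(\ell-f)_+$. Then $h\ge u(x)\ge t$, and $e\le-u$ on the base $S$. The set $\{u\ge h/2\}$ contains a copy of $S$ scaled by $1/2$. By (R1), (12), (8) and (2),
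$$\sum u\epsilon\le-\sum u^2\le-ch^2n|S|.$$
This contradicts (R2) for small $\eta$.

*Positive errors.* Let $\Theta^*$ be the supremum of $\Theta(x,e(x))$ over the points $x\in H_n^\circ$ with $e(x)>0$. It is finite. We assume that it exceeds a large constant, and derive a contradiction.

Choose a point at which the score is at least $\Theta^*/2$, and make it the origin. Put $t=e(0)$, $s=t/4$, $Q=Q_f(0,t)$ and $N=n|Q|$. Subtract from $f$, $\phi$ and the responses an affine function that supports $f$ at $0$. By John's theorem there is a Euclidean norm whose unit ball $E$ satisfies $E\subset Q\subset\sqrt d\,E$. Now
$$f\ge0=f(0),\qquad f\le t\ \text{ on }E,\qquad\phi(0)=-t .$$
By (R1), the bounds (8) apply to every constant multiple of $E$. Let $v=F_1-F_2$ be given by Lemma 2.1.

*(a) The perturbation is local.* Let $\Gamma$ be the set of $y\in H_n$ such that $f(\lambda y)\ge\lambda f(y)-s$ for all $\lambda\in[0,1]$. It contains $\{v>0\}$ and $\{f\le s\}$. We claim that $\Gamma\subset RE$ for a constant $R\ge1$.

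Take $y\in\Gamma$ and $\lambda\in\{1/4,1/2\}$. By convexity, $f\le\lambda f(y)+t$ on $\lambda y+E/2$, and $f((\lambda\pm\frac14)y)\le(\lambda\pm\frac14)f(y)$. Thus $Q_f(\lambda y,3t)$ contains $E/2$ and $\pm y/4$. The convex hull of these has volume at least $c\|y\||Q|$. Also $D(\lambda y)\ge2^{-d}D(0)$. By (3) and (9),
$$\Theta(\lambda y,t')\ge c\max(1,\|y\|)^{\theta/2}\,\Theta^*\qquad\text{for all }t'\ge t/8.\tag{15}$$
By (14), $e(y/2)>-t/4$. Convexity of $\phi$ and the definition of $\Gamma$ now give
$$\phi(y/4)\le\tfrac12\{-t+f(y/2)+t/4\},\qquad f(y/4)\ge\tfrac14f(y)-s\ge\tfrac12f(y/2)-s.$$
Hence $e(y/4)\ge t/8$. Use (15) with $\lambda=1/4$ and $t'=e(y/4)$. The definition of $\Theta^*$ forces $\|y\|\le R$.

*(b) The error is almost nonnegative where $v$ is large.* Fix $\beta\in(0,1/8]$, and suppose that $v(y)\ge\beta t$. Since $v$ is $4t$-Lipschitz, it is positive on $y+\beta E/5$, and there $f=F_1$. Hence $Q_f(y,\beta t)\supset\beta E/5$. Moreover $(1+\beta/(5R))y\in\mathfrak X$, so $D(y)\ge c\beta^dD(0)$. By (9), $\Theta(y,\beta t)\ge c_\beta\Theta^*$. If $\Theta^*\ge C_\beta$, then (14) gives
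$$e>-\beta t\quad\text{on }\{v\ge\beta t\}.\tag{16}$$

On $E/32$ we have $v\ge t/8$, and so $\phi\le2t$. As $\phi(0)=-t$, convexity gives
$$\phi(y)\le-t+96t\|y\|\ \text{ on }E/32,\qquad\phi(y)\ge-t-96t\|y\|\ \text{ everywhere}.\tag{17}$$
In particular, $e\ge t/2$ and $v\ge t/8$ on $E/192$.

*(c) The negative part of the error is small in total.* Consider the cap $u=(4Rt-f)_+$. By convexity, its base lies in $16R\{f\le s\}\subset16R^2E$. By (17), $e\le Ct$ on the base. Hence (2), (R2) and (8) give
$$\sum ue_-\le\sum ue_+-\sum u\epsilon\le Ct^2N.$$
On $\{v>0\}$ we have $f=F_1\le2Rt$, so $u\ge2Rt$ there. Therefore $\sum_{\{v>0\}}e_-\le CtN$.

*(d) Conclusion.* Split the design points into those in $E/192$, the others with $v\ge\beta t$, and those with $0<v<\beta t$. By (8), (16) and part (c),
$$\sum ve\ge ct^2N-C\beta t^2N,$$
where $c$ and $C$ do not depend on $\beta$.

Next apply Lemma 3.1(c) to $F_1$ and $F_2$ on a cube circumscribed about $RE$, with $\tau=\beta t$. Both functions are bounded by $Ct$ on the doubled cube. If $\Theta^*\ge C_\beta$, then (R1) gives $|\sum v\epsilon|\le C\beta t^2N$. But (2), with $a=-v$, says that $\sum ve\le\sum v\epsilon$. For a small constant $\beta$ this is a contradiction. ∎

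### 4.4 Proof of Lemma 3.4

Let $U_k=\{x\in\mathfrak X^\circ:V(x+M(x))\ge kz\}$, where $k$ is a large constant. For $x\in U_k$, (8) shows that every open half of $x+M(x)$ contains a design point. Thus $U_k\subset H_n^\circ$, and $A(k)=\|f\|_{U_k}$ is finite. By (7) there is a constant $C_0\ge1$ such that $x\in U_{C_0k}$ implies $x+\frac34M(x)\subset U_k$. Put $A'=A(C_0k)$. We prove two opposite inequalities between $A'$ and $A(k)$.

Let $\alpha\in(0,1)$ and $x\in U_{C_0k}$. Suppose that $t=|e(x)|\ge\max(1,\alpha A(k))$. Then (3) gives $Q_f(x,t)\supset\alpha M(x)/8$, so $\Theta_1(x,t)\ge c_\alpha k$. For $k\ge C_\alpha$ this contradicts Lemmas 3.2 and 3.3. Hence
$$A'\le B+1+\alpha A(k)\qquad(k\ge C_\alpha).\tag{18}$$

For the opposite inequality, let $x^*$ be the center of the John ellipsoid of $\mathfrak X$. For every $y\in\mathfrak X$ we have $M((x^*+y)/2)\supset c(\mathfrak X-\mathfrak X)$. By (7) there is a constant $C_1\ge C_0$ such that, if $U_{C_1k}\ne\emptyset$, all these midpoints lie in $U_{C_0k}$. We may assume $U_{C_1k}\ne\emptyset$, since we shall prove the lemma for $x\in U_{C_1k}$. Then
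$$f(y)\ge2f((x^*+y)/2)-f(x^*)\ge-3A'\qquad\text{for all }y\in\mathfrak X.$$

Now let $x\in U_k$ with $f(x)>5A'+1$. On one half $W$ of $x+M(x)/2$ we have $f\ge f(x)$. Let $\tilde f$ be the largest convex function with $\tilde f(X_i)\le f(X_i)-\mathbf 1_W(X_i)$ for all $i$. On $H_n$ put $v=f-\tilde f$. Then $0\le v\le1$, and $v=1$ at the design points in $W$.

Suppose that $v(y)>0$. Write $\tilde f(y)$ as a convex combination of the lowered values, and group the points according to whether they lie in $W$. This gives $y=\lambda x'+(1-\lambda)y'$, with $x'\in W\cap H_n$, $y'\in H_n$ and $\lambda>0$, such that
$$f(y)>\lambda(f(x')-1)+(1-\lambda)f(y').$$
Let $b=(x'+y)/2$ and $\mu=(1+\lambda)/2$. Since $y$ lies between $y'$ and $b$, convexity gives
$$f(b)>\mu(f(x')-1)+(1-\mu)f(y')\ge A'.$$
So $b\notin U_{C_0k}$. On the other hand, $M(b)$ contains $M(x)/4$ and $\pm(y-x')/2$. By (7), $D(b)\le CD(x)$, and therefore $y-x'\in CM(x)$.

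Thus $v$ vanishes off $x+CM(x)$. Inequality (2) with $a=-v$ gives
$$f(x)N_n(W)\le\sum_{x+CM(x)}(3A'+B+|\epsilon|).$$
By (8), $f(x)\le C(A'+1)$. We have shown that $A(k)\le C_2(A'+1)$, with $C_2\ge1$ independent of $k$. Choose $\alpha=1/(2C_2)$, and then choose $k$ so that (18) holds. This gives $A(k)\le C$. ∎

### 4.5 Proof of Lemma 3.5

Write $Q=Q_f(x,t)$, and suppose that $\Theta=\Theta_2(x,t)$ is large. By (9), with $Q'=M(x)$ and $t'=\max(t,1)$, we have $V(x+M(x))\ge c\Theta z$. So Lemma 3.4 applies. Use a Euclidean norm whose unit ball satisfies $E\subset M(x)\subset\sqrt d\,E$. Then $f$ is $C$-Lipschitz on $x+E/2$, and $Q\supset c\bar tE$. Hence $|Q|\ge c\bar t^{\,d}D(x)$, which proves (R1).

Let $u=(\ell-f)_+$ be a cap with $u(x)\ge t$. As in Section 4.2, its base $S$ contains a ball of radius $c\bar t$. Let $b$ be the diameter of $S$, and put $\Lambda=|S|/(\bar t^{\,d}D(x))$. Then
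$$cb/\bar t\le\Lambda\le C(b/\bar t)^d .$$
By (12),
$$V(S)\ge c\,\Theta\,\Lambda^{1-\theta}G_d(t).\tag{19}$$
If $b\ge1/4$, then $\Lambda\ge c/\bar t$, and (19) gives $V(S)\ge c\Theta G_{d+1}(t)$. In this case (R2) follows from (13).

Suppose that $b<1/4$, so that $S\subset x+E/4$. The slope of $\ell$ is a subgradient of $f$ at a maximizer of $u$, so it has norm at most $C$. Extend $\ell-f$ from $x+E/2$ to a concave $C$-Lipschitz function $F$ on $\mathbb R^d$. The set $\{F>0\}$ is convex, and therefore equals $S$. Thus $u=(-F)_+-(-F)$ is a difference of convex functions.

Take the first axis along a diameter of $S$. Partition its orthogonal complement into half-open cubes of side $\bar t$. The projection of $S$ has $(d-1)$-dimensional volume at most $C\Lambda\bar t^{\,d}/b$ in these coordinates, and it contains a ball of radius $c\bar t$. Hence it meets at most $C\Lambda\bar t/b$ of the cubes.

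For each such cube, take the interval of first coordinates of the points of $S$ above it, and lengthen this interval by $\bar t$ at each end. Bisect it, and keep bisecting the two end pieces until their lengths are at most $2\bar t$. The products of the resulting half-open intervals with the cubes are disjoint boxes $P$ that cover $S$. Their total volume is at most $C|S|$, and their number is at most
$$C\Lambda(\bar t/b)\log(2+b/\bar t)\le C\Lambda^{1-1/d}\log(2+\Lambda).$$

Every point of $P^+$ is within distance $C\bar t$ of $S$, so $|F|\le Ch$ on $P^+$. Each $P$ lies in a constant dilate of $S$ and has volume at least $c|S|/\Lambda$. By (5), $w(P)\le C\log(2+\Lambda)w(S)$, and so $\sum_Pw(P)\le C\Lambda^{1-\theta}w(S)$. Sum Lemma 3.1(c) over the boxes and use (19):
$$\Big|\sum u\epsilon\Big|\le Ch\tau\{n|S|+\Lambda^{1-\theta}w(S)G_d(\tau)\}\le Ch\tau\,n|S|\left\{1+\frac{G_d(\tau)}{\Theta\,G_d(t)}\right\}.$$
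Taking $\tau=c\eta t$ and $\Theta\ge C_\eta$ proves (R2). ∎

### 4.6 Proof of Lemma 3.6

By (9), $V(x+M(x))\ge cz\,\Theta(x,Q,t)$. By Lemma 3.4, $e$ is continuous and bounded by $C$ on $x+\frac34Q\subset H_n^\circ$.

Suppose that $\|e\|_{x+Q/2}>t$. We use a weighted maximum, a familiar device from interior estimates for elliptic equations. Let $\|\cdot\|_Q$ be the norm with unit ball $Q$, and let $y$ maximize
$$(3/4-\|y-x\|_Q)^{\gamma/2}\,|e(y)|$$
over $x+\frac34Q$. Put $2\rho=3/4-\|y-x\|_Q$ and $s=|e(y)|$. Then $s\ge(8\rho)^{-\gamma/2}t\ge ct$, and $|e|\le2^{\gamma/2}s$ on $y+\rho Q$.

By (3), $\phi$ is within $t$ of an affine function on $x+Q$. Hence $Q'=Q_f(y,s)$ contains $c\rho Q$. Also $D(y)\ge4^{-d}D(x)$. Apply (9) with $K=C/\rho$ to get
$$\Theta(y,Q',t)\ge c\rho^\gamma\,\Theta(x,Q,t).$$
Since $ct\le s\le C$, we have $G_k(s)\le C(t/s)^2G_k(t)\le C\rho^\gamma G_k(t)$ and $\bar s\ge c\bar t$. It follows that $\Theta(y,|e(y)|)\ge c\,\Theta(x,Q,t)$. Both scores are reliable, so this contradicts Lemma 3.3. ∎

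### 4.7 Proof of Lemma 3.7

After a volume-preserving affine map, $\mathfrak X$ has diameter at most $C$. For $x\in\mathfrak X_\delta$, the symmetric set $M(x)$ then contains the centered ball of radius $c\delta$. By (4), $\frac12Q_\phi(x,t)$ contains the centered ball of radius $\rho=ct\delta$. Let $\mathcal N$ be a maximal $\rho$-separated subset of $\mathfrak X_\delta$. It has the covering property.

Let $x\in\mathcal N$ satisfy $|Q_\phi(x,t)|\le\Lambda t^d\delta$, and take $\ell_x$ and $S_x$ from Lemma A.1. Comparing the volume of $Q_\phi(x,t)$ with its inradius shows that $S_x$ lies in the open ball about $x$ of radius $r=C\Lambda t\delta^{-d}$. Moreover $\ell_x\le B+d+1$ on $\mathfrak X$ and $\ell_x(x)\ge-B$, so $\|\nabla\ell_x\|\le C/\delta$.

By convexity along rays from $x$,
$$\phi(y)-\ell_x(y)\ge-t+t\|y-x\|/r\qquad\text{for }y\in\mathfrak X\setminus S_x .$$
So if $\|p-\nabla\ell_x\|<t/r$, every minimizer of $\phi-\langle p,\cdot\rangle$ lies in $S_x$. These balls of slopes are therefore disjoint for points $x$ at distance at least $2r$ from one another. They all lie in a ball of radius $C/\delta$.

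Thus a $2r$-separated family of such points has at most $(Cr/(t\delta))^d$ members. Each ball of radius $2r$ contains at most $(Cr/(t\delta))^d$ points of $\mathcal N$. The product of these bounds is at most $(C\Lambda/\delta)^C$. ∎

## A Appendix: Results from convex geometry

The first lemma is a form of the centered sections of Caffarelli (1996).

**Lemma A.1.** *Under (A3), let $x\in\mathfrak X^\circ$ and $t>0$. There is an affine $\ell$ with $\ell(x)=\phi(x)+t$ such that $\ell-\phi\le(d+1)t$ on $\mathfrak X$, and $S=\{\ell>\phi\}$ is contained in $x+2d\,Q_\phi(x,t)$.*

**Proof.** Minimize $\int_{\mathfrak X}(\ell-\phi)_+$ over the slope of $\ell$. The integral is coercive, because $x$ is interior. It is differentiable, because $\{\ell=\phi\}$ lies in the boundary of the convex set $S$. Its gradient is $\int_S(y-x)\,dy$, so at the minimum $x$ is the centroid of $S$.

By the Minkowski–Radon inequality, $y'=x-(y-x)/d$ lies in $\overline S$ for every $y\in S$. Hence $x\pm(y-x)/d\in\overline S$, which gives $(y-x)/d\in Q_\phi(x,2t)\subset2Q_\phi(x,t)$. Finally, $x=(y+dy')/(d+1)$, and concavity of $\ell-\phi$ gives $t\ge(\ell-\phi)(y)/(d+1)$. ∎

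**Lemma A.2.** *The weight $w$ satisfies (5). For each integer $k\ge1$ there is a family $\mathcal T_k$ of at most $\exp(Ck)$ simplices such that every convex body $W$ with $w(W)\le k$ lies in some $T\in\mathcal T_k$ with $|T|\le C|W|$.*

**Proof.** Let $W\subset W'$ and $\lambda=|W'|/|W|$. Consider the convex hull of the John ellipsoid of $W$ and a point of $W'$. Its volume is at most $|W'|$, so $W'$ lies in the dilate of $W$ by the factor $C\lambda$ about the center of that ellipsoid. The same dilation of $\mathrm{Conv}(W\cup W_0)$ contains $\mathrm{Conv}(W'\cup W_0)$. Hence $|w(W)-w(W')|\le C\log(2\lambda)$. Since $w\ge1$, (5) follows.

Now choose coordinates in which $W_0$ lies between the centered balls of radii $1$ and $d$. If $w(W)\le k$, then
$$|\mathrm{Conv}(W\cup W_0)|\le\exp(k)|W_0|,\qquad|W|\ge\exp(-k)|W_0|.$$
So $W$ lies in the centered ball of radius $C\exp(k)$, and contains a ball of radius $\rho=c\exp(-dk)$.

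Enclose $W$ in a simplex $T_0$ that lies in a constant dilate of $W$. Double $T_0$ about the center of the small ball, and move each vertex to a nearest point of the grid $(\rho/\sqrt d)\mathbb Z^d$. Comparing support functions shows that the resulting simplex contains $T_0$ and lies in its triple. At most $\exp(Ck)$ simplices arise in this way. ∎
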